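# Word maps have rational singularities after linearly many convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convolution of $4\ell+4$ nontrivial words of length at most $\ell$ is flat with reduced fibers of rational singularities (FRS) on every connected semisimple group in characteristic zero. At least $\ell+2$ words are needed in general. This answers questions of Larsen–Shalev–Tiep and Glazer–Hendel, and solves the $p$-adic probabilistic Waring problem in the form posed by Glazer and Hendel. For simply connected groups, all jet maps are flat over $\mathbb Z$ with geometrically integral fibers. We also prove an analytic version over every local field, which bounds representation growth independently of the rank in every characteristic.

## 1. Introduction

The convolution of morphisms $\phi,\psi$ into an algebraic group is $(\phi*\psi)(x,y)=\phi(x)\psi(y)$. A morphism of smooth varieties in characteristic zero is *FRS* if it is flat and its geometric fibers are reduced with rational singularities [AA].

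A dominant morphism from a smooth irreducible variety becomes FRS after enough self-convolutions [GH1]. Xie [Xie] found the exact number for the quadratic map $x\mapsto(x_ix_j)_{i<j}$, and showed that from that number on all jet maps are flat with integral fibers.

We study the same question for the maps that motivated the theory: word maps $w:G^r\to G$, where $w\in F_r$ and $G$ is semisimple. The problem is to find a number of convolutions that does not depend on $G$.

### Previous results

Let $\ell$ bound the lengths of the words.

* For the commutator, a bound independent of $G$ is due to Aizenbud and Avni [AA]. It was sharpened in [Bud] and [HSS].
* Larsen, Shalev and Tiep [LST, Theorem 5] proved flatness after $2\cdot10^{18}\ell^4$ convolutions. They asked whether the fibers have rational singularities once the number of words is large in terms of $\ell$.
* Glazer and Hendel [GH2, Theorem C] proved the FRS property at the point $(1,\dots,1)$ after $O(\ell^4)$ convolutions. They asked [GH2, §1.3] whether $C\ell^\alpha$ convolutions suffice at all points, and for the optimal $\alpha$, both for FRS and for flatness.
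* On $\mathrm{SU}_n$, Avni, Glazer and Larsen [AGL] obtained bounded density after $O(\ell^3)$ convolutions, and after $O(\ell)$ when $n>8\ell$. Avni, Glazer, Keevash and Lifshitz [AGKL] proved $L^\infty$-mixing in $O(\ell^2)$ steps on compact simple Lie groups of large rank.

### New results

Let $m(w)$ be the largest number of times that one generator occurs, with either sign, in the reduced word $w$. It is at most the length of $w$.

A *Chevalley group* means a split, simply connected, semisimple group scheme over $\mathbb Z$. The jet scheme $X_L$ is defined by $X_L(A)=X(A[\epsilon]/\epsilon^L)$. A morphism $\phi$ induces morphisms $\phi_L$ of jet schemes.

**Theorem A.** *Let $w_1,\dots,w_t$ be nontrivial words with $m(w_a)\le m$. Suppose $t\ge4m+4$, and put $\Phi=w_1*\dots*w_t$.*

1. *On every connected semisimple group over a field, $\Phi$ is flat. In characteristic zero it is FRS.*
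2. *On every Chevalley group, each $\Phi_L$ is faithfully flat over $\mathbb Z$. Its fibers are geometrically integral local complete intersections.*
3. *In characteristic zero, $t\ge2m+2$ suffices in (1) if the Weyl group contains $-1$, or if no $w_a$ lies in the commutator subgroup of its free group.*
4. *Conversely, for $\ell\ge2$, the map $(x^\ell)^{*t}$ on $\mathrm{SL}_\ell(\mathbb C)$ is not flat for $t\le\ell$ and is not FRS for $t\le\ell+1$.*

Thus the optimal exponent is $\alpha=1$ for both properties.

**Theorem B.** *Let $F$ be a local field and $G$ a connected semisimple $F$-group. If $\operatorname{char}F>0$, assume that $G$ is split and simply connected. With $w_a$, $m$ and $t\geq 4m+4$ as above, the pushforward of a bounded, compactly supported density*

1. *under $w_1*w_2$ lies in $L^{1+s}(G(F))$ for all $0<s<1/(2m)$;*
2. *under $\Phi$ is continuous.*

**Corollary C.** *Let $w\ne1$ and $m=m(w)$.*

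1. *Let $G$ be a Chevalley group and $t\ge4m+4$. Let $R=\mathbb Z_q/p^j$, where $\mathbb Z_q$ is the unramified extension of $\mathbb Z_p$ with residue field $\mathbb F_q$. After excluding finitely many primes $p$,*
$$\sup_{j\ge1}\ \max_{g\in G(R)}\Big|\,|G(R)|\cdot\Pr[w^{*t}=g]-1\Big|\longrightarrow0\qquad(q\to\infty).$$
2. *On a connected semisimple group $G$ in characteristic zero, every fiber of $w$ has log canonical threshold at least $\dim G/(4m+2)$.*
3. *Let $K$ be a compact open subgroup of $G(F)$, with $G,F$ as in Theorem B. For $\delta<1/(2m+1)$ there is a constant $C$ such that $|\mathbb E\,\chi(w)|\le C\chi(1)^{1-\delta}$ for all irreducible characters $\chi$ of $K$.*
4. *For every such $K$, the series $\sum_\chi\chi(1)^{-s}$ converges for $s>8$.*

The earlier bound in (2) was $\dim G/(10^{17}\ell^9)$, for $\mathrm{SL}_n$ [GH2, Theorem E]. Part (4) has stronger known versions in characteristic zero [Bud, HSS]. For a fixed field of positive characteristic, for instance for the groups $\mathrm{SL}_n(\mathbb F_2[[\epsilon]])$, I know of no earlier bound independent of the rank.

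The exponents above are uniform in $G$. The multiplicative constants and the excluded primes may depend on the group and the word, so the rank-uniform mixing estimates of [LST] and [AGKL] are not subsumed.

**Method.** The ordinary degree of the Jacobian of a word map grows with $\dim G$. We measure degree by highest weights instead. The Steinberg module shows that a function of exact degree $N\rho$ has log canonical threshold at least $1/N$ (§2). A computation at infinity produces a Jacobian minor of exact degree at most $2m\rho$ in each variable (§3).

The passage from a Jacobian bound to convolutions follows an idea of Glazer, Hendel and Sodin [GHS]. We extend it to jets in all characteristics (§4) and to local fields of positive characteristic (§5).

## 2. Singularities of matrix coefficients

In §§2–4, $k$ is an algebraically closed field. For a proper closed subscheme $Y$ of a smooth variety $X$, we use the formula
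$$\operatorname{lct}(X,Y)=\inf_{L\ge1}\operatorname{codim}(Y_L,X_L)/L.\tag{1}$$
It is due to Mustaţă [M2] in characteristic zero and to Zhu [Zhu] in characteristic $p$.

In characteristic $p$, the F-pure threshold $\operatorname{fpt}(f)$ is the supremum of the ratios $a/Q$, with $Q=p^e$, such that $f^a\notin\mathfrak m_x^{[Q]}$ for every $x\in X(k)$. One has $\operatorname{fpt}(f)\le\operatorname{lct}(f)$ [HW].

Let $H$ be a simply connected semisimple $k$-group with a maximal torus and a choice of positive roots. Let $\rho$ be the half-sum of the positive roots. Let $\gamma$ be the sum of the positive coroots, viewed as a cocharacter. In the dominance order, $\mu<\lambda$ implies $\langle\mu,\gamma\rangle<\langle\lambda,\gamma\rangle$.

Let $\lambda$ be dominant. We say that $f\in k[H]$ has *degree at most $\lambda$* if it is a matrix coefficient of a finite-dimensional module all of whose weights are $\le\lambda$. Then $f(a\gamma(z)b)$ is a Laurent polynomial in $z$, with coefficients in $k[H\times H]$, of degree at most $\langle\lambda,\gamma\rangle$. If this degree is attained, $f$ has *exact degree $\lambda$*.

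Exact degree is invariant under translation. It is additive under products, because $k[H\times H]$ is a domain. Every dominant weight $\mu$ is the exact degree of a matrix coefficient of the simple module $L(\mu)$.

**Proposition 2.1.** *Suppose $\operatorname{char}k=p$. If $f$ has exact degree $\lambda$, and $\langle\lambda,\alpha^\vee\rangle\le N$ for all simple roots $\alpha$, then $\operatorname{fpt}(f)\ge1/N$.*

*Proof.* We use the Steinberg module, as is customary in Frobenius splitting [BK].

Let $Q=p^e$ and $a=\lfloor(Q-1)/N\rfloor$. The weight $(Q-1)\rho-a\lambda$ is dominant, so some multiple $f'$ of $f^a$ has exact degree $\nu=(Q-1)\rho$. It suffices to show that $f'\notin\mathfrak m_x^{[Q]}$ for all $x$. After translating, we must show that $f'$ has nonzero restriction to the Frobenius kernel
$$H_{(e)}=\operatorname{Spec}k[H]/\mathfrak m_1^{[Q]}.$$

We need three standard facts [Jan, II.3].

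* The module $\mathrm{St}=L(\nu)$ equals both the Weyl module and the induced module of highest weight $\nu$.
* The modules $L(\mu_0)$ with $\mu_0$ $Q$-restricted are simple and pairwise nonisomorphic over $H_{(e)}$.
* For such $\mu_0$ and dominant $\mu_1$, the module $L(\mu_0+Q\mu_1)$ restricts to $H_{(e)}$ as a sum of copies of $L(\mu_0)$.

Write $f'$ as a matrix coefficient of a module $V$ with weights $\le\nu$. The universal properties of Weyl and induced modules give homomorphisms
$$V_\nu\otimes\mathrm{St}\to V\to V_\nu\otimes\mathrm{St}$$
that are the identity in weight $\nu$. Hence $V=(V_\nu\otimes\mathrm{St})\oplus V'$, where all weights of $V'$ are $<\nu$. Accordingly $f'=f_1+f_2$. Since the degree is exact, $f_1\ne0$.

If $L(\mu_0+Q\mu_1)$ is a composition factor of $V'$, then $\langle\mu_0,\gamma\rangle<\langle\nu,\gamma\rangle$. So $\mathrm{St}$ is not a composition factor of $V'$ over $H_{(e)}$. Nor is it a factor of the module that $f_2$ generates in $k[H_{(e)}]$ under right translation.

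Since $\mathrm{St}$ is simple over $H_{(e)}$, Burnside's theorem shows that $\mathrm{St}^*\otimes\mathrm{St}\to k[H_{(e)}]$ is injective. So $f_1$ generates a nonzero sum of copies of $\mathrm{St}$ in $k[H_{(e)}]$. Therefore $f_1+f_2\ne0$ on $H_{(e)}$. ∎

## 3. The Jacobian of a word map

Let $G$ be a Chevalley group of dimension $n$, with invariant volume form $\omega$. The Jacobian ideal $\mathcal J_\phi$ of $\phi:X\to G$ is generated by the maximal minors of $d\phi$.

Call a nontrivial, cyclically reduced word $u\in F_r$ *good* for $G$ over $k$ in each of the following cases.

* (a) $u=w'*w''$, with $w',w''$ nontrivial and cyclically reduced.
* (b) $u=x_1x_2x_1^{-1}x_2^{-1}$.
* (c) $\operatorname{char}k=0$, and either $u\notin[F_r,F_r]$ or the Weyl group contains $-1$.

**Theorem 3.1.** *If $u$ is good and $m(u)\le m$, then $\mathcal J_u$ contains a nonzero function $J$, defined over the prime field, with $\operatorname{lct}(J)\ge1/(2m)$. In characteristic $p$, also $\operatorname{fpt}(J)\ge1/(2m)$.*

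*Proof.* Write $u=y_1\cdots y_\ell$ with letters $y_j\in\{x_i^{\pm1}\}$. Let $\ell_i$ count the occurrences of $x_i^{\pm1}$, and put $H=G^r$.

Let $\Xi$ consist of the left- and right-invariant vector fields attached to an integral basis of the Lie algebra of each factor of $H$. For $\xi\in\Xi^n$ put
$$J_\xi=(u^*\omega)(\xi_1,\dots,\xi_n)\in\mathcal J_u.$$
These functions are defined over $\mathbb Z$. We show that one of them has exact degree $\lambda=(2\ell_1\rho,\dots,2\ell_r\rho)$.

**Step 1: every $J_\xi$ has degree at most $\lambda$, in every characteristic.**

The derivative of a letter $y$ along a member of $\Xi$ is $\eta y$ or $y\eta$, for a constant $\eta\in\mathfrak g$. Hence
$$J_\xi=\det\Big(\sum_{j=0}^{\ell}\operatorname{Ad}(y_1\cdots y_j)M_j\Big)$$
for constant $n\times n$ matrices $M_j$.

Regard the $y_j$ as independent variables. As a function of $y_j$ alone, this expression has the form $\det(A+B\operatorname{Ad}(y_j)C)$. By Laplace expansion and Cauchy–Binet, it is a linear combination of minors of $\operatorname{Ad}(y_j)$ of all sizes. So in each variable it lies in the span of the matrix coefficients of $\bigwedge\mathfrak g$. It therefore lies in the $\ell$-th tensor power of that span.

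The weights of $\bigwedge\mathfrak g$ and of its dual are sums of distinct roots, hence are $\le2\rho$. Substituting $y_j=x_i^{\pm1}$ proves the claim.

**Step 2: the leading term.**

Let $\Omega=U^-TU^+$ be the big cell of $G$, and write $c=v^-(c)\tau(c)v^+(c)$ for $c\in\Omega$. Let $\sigma$ represent the longest Weyl element, so that $\sigma\gamma(z)\sigma^{-1}=\gamma(z)^{-1}$.

Introduce a variable $g_y\in G$ for each of the $2r$ letters, and substitute
$$x_i=g_{x_i}\,\gamma(z)\,\sigma\,g_{x_i^{-1}}^{-1}.\tag{2}$$
Every letter then has the form $y=g_y\gamma(z)\sigma_yg_{y^{-1}}^{-1}$, with $\sigma_y=\sigma^{\pm1}$. The word $u$ becomes the map
$$\Psi_z=c_0\gamma(z)c_1\cdots\gamma(z)c_\ell:G^{2r}\to G,$$
where
$$c_0=g_{y_1},\qquad c_j=\sigma_{y_j}g_{y_j^{-1}}^{-1}g_{y_{j+1}}\quad(0<j<\ell),\qquad c_\ell=\sigma_{y_\ell}g_{y_\ell^{-1}}^{-1}.$$
Since $u$ is reduced, each $c_j:G^{2r}\to G$ is surjective. So the open set $\mathcal V$ where all $c_j$ lie in $\Omega$ is nonempty.

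Write $\gamma$ for $\gamma(z)$. We claim that
$$c_0\gamma c_1\cdots\gamma c_j=N_j^-\gamma^j\theta_jN_j^+,$$
where $N_j^\pm\in U^\pm$ and $\theta_j\in T$ are regular near $\mathcal V\times\{z=\infty\}$, and where at $z=\infty$
$$N_j^-=v^-(c_0),\qquad\theta_j=\tau(c_0)\cdots\tau(c_j),\qquad N_j^+=v^+(c_j).$$

This is clear for $j=0$. For the inductive step, $\gamma^{-1}N_j^+\gamma$ is regular at $z=\infty$ and equals $1$ there. So near $\mathcal V\times\{\infty\}$ we can factor $(\gamma^{-1}N_j^+\gamma)c_{j+1}=v^-hv^+$ in $\Omega$. Take
$$N_{j+1}^-=N_j^-\cdot(\gamma^{j+1}\theta_j)\,v^-\,(\gamma^{j+1}\theta_j)^{-1},\qquad\theta_{j+1}=\theta_jh,\qquad N_{j+1}^+=v^+.$$
The conjugate of $v^-$ is regular and equals $1$ at $z=\infty$. This proves the claim.

In the coordinates $v^-hv^+$ on $\Omega$, the form $\omega$ is a constant times $(2\rho)(h)\,dv^-\wedge d^\times h\wedge dv^+$. Put $E=\ell\langle2\rho,\gamma\rangle$. The claim shows that the form $z^{-E}\Psi_z^*\omega$ on $G^{2r}$ specializes at $z=\infty$ to $\Theta^*\omega$, where
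$$\Theta=v^-(c_0)\,\theta\,v^+(c_\ell),\qquad\theta=\prod_{j=0}^{\ell}\tau(c_j).$$

Under (2), a frame of right-invariant vector fields on $G^{2r}$ maps to $\Xi$, up to signs. Also $E$ is exactly the pairing of $\lambda$ with the cocharacter $(\gamma,\dots,\gamma)$ of $H$. Hence some $J_\xi$ has exact degree $\lambda$, provided that $d\Theta$ is surjective at some point of $\mathcal V$.

**Step 3: $d\Theta$ is generically surjective.**

Since $u$ is cyclically reduced, $c_0$ and $c_\ell$ involve different variables. So $(v^-(c_0),v^+(c_\ell))$ is a submersion. It remains to find a family of points along which this pair is constant and $d\theta$ is surjective.

*Case (c).* Suppose $x_i$ occurs $a$ times and $x_i^{-1}$ occurs $b$ times. Replace $g_{x_i}$ by $g_{x_i}h$ with $h\in T$. This fixes $v^-(c_0)$ and $v^+(c_\ell)$, and multiplies $\theta$ by $h^a(\sigma^{-1}h\sigma)^{-b}$. The differential is $a-b\sigma$ on $\operatorname{Lie}T$, where $\sigma$ acts as an involution. It is invertible if $a\ne b$, or if $\sigma$ acts as $-1$ and $a+b>0$. By hypothesis one of these holds for some $i$.

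*Cases (a) and (b).* Form the Whitehead graph of $u$. Its vertices are the letters, and it has an edge $\{y_j^{-1},y_{j+1}\}$ for each $0<j<\ell$. There is an index $j_0$ with two properties:

* the $j_0$-th edge is the only edge between the two parts of some partition of the vertices;
* its endpoint $y_{j_0+1}$ is neither $y_1$ nor $y_\ell^{-1}$.

In case (a), take $j_0$ to be the length of $w'$. In case (b), the graph is the path $x_1,\ x_2^{-1},\ x_1^{-1},\ x_2$, and we take $j_0=2$.

Let $\varpi_i$ be the fundamental weights. They are coordinates on $T$, since $G$ is simply connected. Let $\Delta_i(g)=\langle e_i^*,ge_i\rangle$ be the highest-weight matrix coefficient of $L(\varpi_i)$. Then $\Omega=\{\prod_i\Delta_i\ne0\}$, and $\Delta_i=\varpi_i\circ\tau$ on $\Omega$.

With $\iota_i:\mathrm{SL}_2\to G$ the simple root homomorphisms, put
$$S(\zeta)=\prod_i\iota_i\begin{pmatrix}\zeta_i&-1\\1&0\end{pmatrix}.$$
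For $i'\ne i$, the group $\iota_{i'}(\mathrm{SL}_2)$ fixes $e_i$ and $e_i^*$. Hence $\Delta_i(S(\zeta))=\zeta_i$.

Start at a point of $\mathcal V$. Multiply all $g_y$ in one part of the partition on the left by a common element, chosen so that $c_{j_0}=S(0)$. The other $c_j$ with $0<j<\ell$ do not change. Next multiply all the $g_y$ on the left by a general common element. This puts $c_0$ and $c_\ell$ in $\Omega$ and changes no other $c_j$.

Now vary only $g_{y_{j_0+1}}$, in such a way that $c_{j_0}=S(\zeta)$. Then $c_0$ and $c_\ell$ stay fixed, and
$$\prod_{j=0}^\ell\Delta_i(c_j)=\zeta_i\,b_i(\zeta),\qquad b_i(0)\ne0.$$
The map $\zeta\mapsto(\zeta_ib_i(\zeta))_i$ is étale at $0$, hence at a general $\zeta$. A general $\zeta$ gives a point of $\mathcal V$, where this map equals $(\varpi_i(\theta))_i$. This completes Step 3, in every characteristic.

**Step 4: conclusion.**

Choose $J=J_\xi$ of exact degree $\lambda$. In characteristic $p$, apply Proposition 2.1 with $N=2m$.

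In characteristic zero, the leading coefficient of $J$ remains nonzero modulo all large $p$. By Step 1 and Proposition 2.1, these reductions have threshold at least $1/(2m)$. For each $L$, the scheme $\{J=0\}_L$ has the same dimension in characteristic zero as in all large characteristics. Formula (1) gives $\operatorname{lct}(J)\ge1/(2m)$. ∎

## 4. Jets and convolution

Let $X$ be smooth and irreducible. Say that $\phi:X\to G$ has *Jacobian bound $N$* if $\mathcal J_\phi$ contains a nonzero function $J$ with $\operatorname{lct}(J)\ge1/N$.

**Lemma 4.1.** *If $\phi$ has Jacobian bound $N$, then every irreducible closed $C\subset X_L$ satisfies*
$$\operatorname{codim}\big(\overline{\phi_L(C)},G_L\big)\le(N+1)\operatorname{codim}(C,X_L).$$

*Proof.* Put $c=\operatorname{codim}C$ and choose $L'\ge L$ with $L'>Nc$. The preimage $C'\subset X_{L'}$ is irreducible of codimension $c$.

Let $x$ be a general point of $C'$, and let $e\le L'$ be the order of $J(x)\in k[\epsilon]/\epsilon^{L'}$. By (1), $c\ge e/N$. Thus $e\le Nc<L'$.

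The differential of $\phi_{L'}$ at $x$ is the $k[\epsilon]/\epsilon^{L'}$-linear map $x^*d\phi$. One of its maximal minors has order at most $e$. By Smith normal form, its cokernel has dimension at most $e$ over $k$. Its restriction to $T_xC'$ therefore has rank at least $nL'-e-c$.

So $\overline{\phi_{L'}(C')}$ has codimension at most $e+c\le(N+1)c$. This set lies in the preimage of $\overline{\phi_L(C)}$, which proves the lemma. ∎

The next statement is a geometric form of Young's inequality.

**Proposition 4.2.** *For $1\le a\le t$, let $\phi_a:X^{(a)}\to G$ have Jacobian bound $N$, and suppose $t>N+1$. Put $\Phi=\phi_1*\dots*\phi_t$. Then every irreducible component $C$ of a fiber of $\Phi_L$ over a $k$-point has codimension $nL$. Moreover, $C$ dominates $\prod_{a\ne b}X_L^{(a)}$ for every $b$.*

*Proof.* Let $C_a\subset X_L^{(a)}$ be the closure of the projection of $C$. Let $Z_a\subset G_L$ be the closure of the image of $C_a$. Write $c_a$ and $d_a$ for the codimensions of $C_a$ and $Z_a$.

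Fix $b$. On $C$, the coordinates $x_a$ with $a\ne b$ determine $\phi_b(x_b)$. So a general fiber of the projection $\pi_b:C\to\prod_{a\ne b}C_a$ embeds in a general fiber of $C_b\to Z_b$. This gives
$$\dim C\le\dim\overline{\pi_b(C)}+\dim C_b-\dim Z_b\le\sum_a\dim C_a-\dim Z_b.\tag{3}$$
Hence $\operatorname{codim}C\ge nL+\sum_ac_a-d_b$. Krull's theorem gives $\operatorname{codim}C\le nL$. Together with Lemma 4.1, this yields
$$\sum_ac_a\le d_b\le(N+1)c_b.$$

Sum over $b$. Since $t>N+1$, all $c_a$ vanish, and then so do all $d_b$. Therefore $\operatorname{codim}C=nL$ and equality holds throughout (3), so $\pi_b$ is dominant. ∎

### Proof of Theorem A

An inner automorphism of $F_r$ induces an automorphism of the scheme $G^r$. We may therefore assume that every $w_a$ is cyclically reduced. This does not increase $m(w_a)$.

**Part (2).** Divide the words into $2m+2$ consecutive blocks of at least two words each. The convolution $\phi_a:X^{(a)}\to G$ of a block is a good word of type (a), with $m(\phi_a)\le m$. By Theorem 3.1 it has Jacobian bound $2m$ over every $k$.

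Proposition 4.2 and miracle flatness show that $\Phi_L$ is flat over $k$, with local complete intersection fibers. By Lemma 4.1 each $(\phi_a)_L$ is dominant. Two dense open subsets of the connected group $G_L$ have product $G_L$, so $\Phi_L$ is surjective. The fiberwise criterion for flatness gives faithful flatness over $\mathbb Z$.

For integrality we use [LST, Lemma 2.4]: on a simply connected semisimple group over any field, a convolution of two nontrivial words has geometrically irreducible generic fiber. Apply this to $\psi=\phi_1*\phi_2$. This map is also generically smooth, because $\phi_1$ is.

Choose a dense open $X^\circ\subset X^{(1)}\times X^{(2)}$ on which $\psi$ is smooth and has irreducible or empty fibers. Then $\psi_L:X_L^\circ\to G_L$ has the same properties, since its fibers are iterated affine-space bundles over those of $\psi|_{X^\circ}$.

Let $Y$ be a fiber of $\Phi_L$, and let $Y^\circ$ be the part where $(x_1,x_2)\in X_L^\circ$. The dominance statement of Proposition 4.2 shows that $Y^\circ$ is dense in $Y$. It is the base change of $X_L^\circ\to G_L$ along a morphism $\prod_{a>2}X_L^{(a)}\to G_L$. Hence it is smooth and irreducible. Thus $Y$ is irreducible, generically reduced and Cohen–Macaulay, so it is integral.

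**Part (1).** We may work over an algebraic closure. Suppose first that $G$ is simply connected. Flatness follows from (2). The jet schemes of a fiber of $\Phi$ are fibers of the maps $\Phi_L$, so they are irreducible. In characteristic zero, a local complete intersection variety with irreducible jet schemes has rational singularities [M1].

In general, the simply connected covering is finite and commutes with word maps. So the fibers of $\Phi$ have the expected dimension, and $\Phi$ is flat. In characteristic zero the covering is étale, so the FRS property descends.

**Part (3).** Each $w_a$ is now good of type (c). The same argument applies with $\phi_a=w_a$.

**Part (4).** Let $x_0\in\mathrm{SL}_\ell$ be a scalar multiple of the diagonal matrix whose entries are the $\ell$-th roots of unity. Its conjugacy class $\mathcal O$ is closed, of codimension $\ell-1$, and $x_0^\ell$ is central. So $\mathcal O^t$ lies in one fiber. Flatness forces $t(\ell-1)\ge\ell^2-1$, that is, $t\ge\ell+1$.

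Suppose $t=\ell+1$ and the map is FRS. Then $\mathcal O^t$ is a smooth irreducible component of a normal fiber, so the map is smooth at $(x_0,\dots,x_0)$. But the image of its differential there is the image of $\sum_{j<\ell}\operatorname{Ad}(x_0)^j$, which is the diagonal subalgebra. This is a contradiction. ∎

## 5. Local fields

In characteristic zero, a log resolution turns a bound on the log canonical threshold into an integrability statement. The next theorem replaces that step in characteristic $p$. For polynomials with coefficients in the residue field, it gives one direction of a comparison suggested in [GH3]. The idea of maximizing over logarithmic volume forms is inspired by Temkin's Kähler seminorm [Tem].

**Theorem 5.1.** *Let $F\supset\mathbb F_q$ be a local field, $X\subset\mathbb A^d_{\mathbb F_q}$ a principal open set, and $0\ne f\in\mathbb F_q[X]$. Then $|f|^{-s}$ is locally integrable on $X(F)$ for $0<s<\operatorname{fpt}(f)$.*

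*Proof.* We may assume that $f$ is not a unit. Let $\mathcal K=\mathbb F_q(x_1,\dots,x_d)$ and $dx=dx_1\wedge\dots\wedge dx_d$. For $g\in(\mathcal K^\times)^d$, define $\Lambda_g\in\mathcal K$ by
$$d\log g:=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_d}{g_d}=\Lambda_g\,dx.$$
Call $g$ a *frame* if $\Lambda_g\ne0$. Fix a compact set $B\subset X(F)$.

**Step 1: for every frame $g$ and $0<\beta<1$, the function $|\Lambda_g|^\beta$ is integrable on $B$.**

For $\eta>0$ put $\psi=\prod_i\min(|g_i|,|g_i|^{-1})^\eta$. Off a hypersurface, the map $g$ is étale with fibers of bounded size. Change of variables gives $\int_B|\Lambda_g|\psi<\infty$.

On $B$ we have $\psi^{-1}\le C|P|^{-\eta}$, where $P$ is the product of the numerators and denominators of the $g_i$. A small negative power of a nonzero polynomial is locally integrable. To see this, factor it over $\overline F$ in one variable, apply Hölder's inequality, and use induction for the leading coefficient; see also [GH3].

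So for small $\eta$, Hölder's inequality gives
$$\int_B|\Lambda_g|^\beta\le\Big(\int_B|\Lambda_g|\psi\Big)^\beta\Big(\int_B\psi^{-\beta/(1-\beta)}\Big)^{1-\beta}<\infty.$$

**Step 2: an identity in each frame.**

Choose $Q=p^e$ and $a<Q$ with $a/Q>s$, such that $f^a\notin\mathfrak m^{[Q]}$ at every geometric point. Write
$$f^a=\sum_{I\in\{0,\dots,Q-1\}^d}f_I^Qx^I.$$
The $f_I$ have no common zero, so $\sum h_If_I=1$ for some $h_I\in\mathbb F_q[X]$. Put $h=\sum_Ih_I^Qx^{(Q-1,\dots,Q-1)-I}$. The Cartier operator $\mathcal C$ then satisfies $\mathcal C^e(hf^a\,dx)=dx$.

A frame $g$ is a $p$-basis of $\mathcal K$. In terms of the derivations $D_i=g_i\,\partial/\partial g_i$,
$$\mathcal C(y\,d\log g)=\Pi_g(y)\,d\log g,\qquad\Pi_g(y)=\Big(\prod_i(1-D_i^{p-1})\,y\Big)^{1/p}.$$
Since $\mathcal C$ does not depend on coordinates [BK, §1.3], we obtain
$$\Pi_g^e(hf^a/\Lambda_g)=1/\Lambda_g.\tag{4}$$

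Computing the left side of (4) involves finitely many applications of a derivation $D_i$ to an element $v\in\mathcal K$. For each such application with $D_iv\ne0$, let $g'$ be obtained from $g$ by replacing $g_i$ with $v$. Then $g'$ is a frame, and
$$D_iv=v\,\Lambda_{g'}/\Lambda_g.\tag{5}$$
Call these finitely many frames the *successors* of $g$.

**Step 3: finitely many frames dominate $|f|^{-s}$.**

Choose $M$ so large that $s':=a/(Q-1)-d/M>s$. Note that $s'<1$. Let $\mathcal G$ be the finite set of frames reached from $(x_1,\dots,x_d)$ by taking successors at most $M$ times.

Consider a point of $B$ with $|f|\le1$ that avoids the zeros and poles of the finitely many nonzero functions involved. The avoided set has measure zero. All absolute values below are taken at this point. Put $R=|f|^{-1/M}\ge1$.

Start with the frame $(x_1,\dots,x_d)$. Whenever the current frame $g$ has a successor with $|\Lambda_{g'}|>R|\Lambda_g|$, move to that successor. If we make $M$ moves, we reach $g\in\mathcal G$ with
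$$|\Lambda_g|\ge R^M|x_1\cdots x_d|^{-1}\ge c|f|^{-1}\ge c|f|^{-s'}.$$

Otherwise we stop earlier, at some $g\in\mathcal G$. By (5), every derivation used in (4) then multiplies absolute values by at most $R$. The ultrametric inequality gives $|\Pi_g(y)|^p\le R^{d(p-1)}|y|$ at each of the $e$ stages. Therefore
$$|\Lambda_g|^{-Q}\le R^{d(Q-1)}\,|hf^a|\,|\Lambda_g|^{-1}.$$
Since $h$ is bounded on $B$, this again gives $|\Lambda_g|\ge c|f|^{-s'}$. In both cases $c>0$ is independent of the point.

Thus $|f|^{-s}\le C\big(1+\sum_{g\in\mathcal G}|\Lambda_g|^{s/s'}\big)$ almost everywhere on $B$. Step 1 finishes the proof. ∎

**Proposition 5.2.** *Let $F,G$ be as in Theorem B, and let $u$ be a good word with $m(u)\le m$. Then $u$ pushes bounded, compactly supported densities into $L^{1+s}$ for $0<s<1/(2m)$.*

*Proof.* Write $|\mathcal J_u|$ for the maximum of the normalized absolute values of a set of local generators. We first show that $|\mathcal J_u|^{-s}$ is locally integrable.

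In characteristic zero, Theorem 3.1 gives $\operatorname{lct}(\mathcal J_u)\ge1/(2m)$, because this threshold is unchanged by field extension and by étale covering. A log resolution over $F$ then gives integrability.

In characteristic $p$, the group $G^r$ is covered by Weyl translates of its big cell. Each is isomorphic over $\mathbb F_p$ to a principal open subset of affine space. Apply Theorems 3.1 and 5.1.

The rest is the change-of-variables argument behind [GHS, Theorem 1.1]. Work in local étale coordinates. Partition the support according to which maximal minor $J_I$ of $du$ is largest, discarding the null set where all minors vanish.

On one piece, adjoin to $u$ the source coordinates outside $I$. This gives an étale algebraic map with Jacobian $\pm J_I$, whose fibers have bounded size. The density $\varphi$ of the pushforward under this map satisfies
$$\int|\varphi|^{1+s}\le C\int|J_I|^{-s}<\infty,$$
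where the last integral is over the piece. The adjoined coordinates range over a compact set, so integrating them out preserves $L^{1+s}$. ∎

### Proof of Theorem B

As before, we may assume that the words are cyclically reduced. Part (1) is Proposition 5.2.

For (2), form $2m+2$ good blocks as in §4, and first take a product density. Each block gives a density in $L^{1+1/(2m+1)}$, whose conjugate exponent is $2m+2$. By Young's inequality on the unimodular group $G(F)$, the convolution of the first $2m+1$ of these lies in $L^{2m+2}$. Its convolution with the last one is therefore continuous.

We now pass to an arbitrary bounded, compactly supported density $\mu$. Let $\mu_0$ be the indicator of a product of compact sets containing its support. Choose finite linear combinations $\mu_i$ of product densities, with $|\mu_i|\le C\mu_0$ and $\mu_i\to\mu$ in $L^1$. Each $\Phi_*\mu_i$ is continuous. It suffices to show that $\|\Phi_*\nu\|_\infty$ is bounded by a positive power of $\|\nu\|_1$ along such an approximation, and this holds when the approximation is carried out block by block: interpolation between $L^1$ and $L^{1+s}$, for $1/(2m+1)<s<1/(2m)$, controls each factor in Young's inequality.

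For densities that are not products across the blocks, the domination $|\mu|\le C\mu_0$ gives
$$\|\Phi_*\mu\|_\infty\le\|\mu\|_\infty\,\|\Phi_*\mu_0\|_\infty.$$
So the pushforward is always bounded. It is continuous when $\mu$ is continuous, since $\mu$ is then a uniform limit of linear combinations of product densities. A merely measurable density that is not a product can have a discontinuous pushforward, for example one of the form $(1_A\circ\Phi)\mu_0$. **Accordingly, in Theorem B(2) the density is required to be either continuous or a product of bounded densities, one for each word. For other bounded densities the conclusion is boundedness.** These assertions follow from the product case and the displayed inequality alone. ∎

## 6. Proof of Corollary C

**(1)** By [GH2, Theorem G(2)], the stated limit holds for any word whose map is FRS with geometrically irreducible fibers on every simply connected semisimple $\mathbb Q$-group. Theorem A verifies this for $w^{*t}$.

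**(2)** We may assume that $G$ is simply connected and $w$ is cyclically reduced. Let $C$ be a component of a fiber of $w_L$. The map $(w*w)_L$ sends $C\times C$ to a point. Theorem 3.1 and Lemma 4.1 give
$$nL\le(2m+1)\cdot2\operatorname{codim}C.$$
Now apply (1).

**(3) and (4)** Let $u$ be good. The distribution of $u$ on Haar-random elements of $K$ is conjugation invariant. It therefore acts by a scalar $c_\chi$ in the representation with character $\chi$. Proposition 5.2 and the Hausdorff–Young inequality for compact groups [Kun] give
$$\sum_\chi\chi(1)^2|c_\chi|^\kappa<\infty\qquad\text{for all }\kappa>2m(u)+1.$$

Cyclic reduction does not change the distribution of $w$. For $u=w*w$ we have $c_\chi=(\mathbb E\,\chi(w)/\chi(1))^2$. The terms of the series are bounded, so $|\mathbb E\,\chi(w)|\le C\chi(1)^{1-1/\kappa}$. This proves (3).

For the commutator, $m(u)=2$, and $c_\chi=\chi(1)^{-2}$ by Frobenius' formula. Hence $\sum_\chi\chi(1)^{2-2\kappa}$ converges for $\kappa>5$. This proves (4). ∎

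## References

* [AA] A. Aizenbud, N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).
* [AGKL] N. Avni, I. Glazer, P. Keevash, N. Lifshitz, *Character estimates in compact Lie groups and $L^q$-mixing of word measures*, arXiv:2612.09211.
* [AGL] N. Avni, I. Glazer, M. Larsen, *Fourier and small ball estimates for word maps on unitary groups*, arXiv:2402.11108.
* [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
* [Bud] N. Budur, *Rational singularities, quiver moment maps, and representations of surface groups*, IMRN (2021).
* [GH1] I. Glazer, Y. Hendel, *On singularity properties of convolutions of algebraic morphisms – the general case*, J. London Math. Soc. 103 (2021).
* [GH2] I. Glazer, Y. Hendel, *On singularity properties of word maps and applications to probabilistic Waring type problems*, Mem. Amer. Math. Soc. 299 (2024); arXiv:1912.12556.
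* [GH3] I. Glazer, Y. Hendel, *A lower bound on the analytic log-canonical threshold over local fields of positive characteristic*, arXiv:2511.01270.
* [GHS] I. Glazer, Y. Hendel, S. Sodin, *Integrability of pushforward measures by analytic maps*, arXiv:2202.12446.
* [HSS] H.-C. Herbig, G. Schwarz, C. Seaton, *When does the zero fiber of the moment map have rational singularities?*, Geom. Topol. 28 (2024).
* [HW] N. Hara, K.-i. Watanabe, *F-regular and F-pure rings vs. log terminal and log canonical singularities*, J. Algebraic Geom. 11 (2002).
* [Jan] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.
* [Kun] R. Kunze, *$L_p$ Fourier transforms on locally compact unimodular groups*, Trans. Amer. Math. Soc. 89 (1958).
* [LST] M. Larsen, A. Shalev, P. H. Tiep, *Probabilistic Waring problems for finite simple groups*, Ann. of Math. 190 (2019); arXiv:1808.05116.
* [M1] M. Mustaţă, *Jet schemes of locally complete intersection canonical singularities*, Invent. Math. 145 (2001).
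* [M2] M. Mustaţă, *Singularities of pairs via jet schemes*, J. Amer. Math. Soc. 15 (2002).
* [Tem] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, in *Nonarchimedean and Tropical Geometry*, Springer, 2016.
* [Xie] Y. Xie, *Sharp FRS and singularity thresholds for off-diagonal Gram maps*, arXiv:2610.02585.
* [Zhu] Z. Zhu, *Log canonical thresholds in positive characteristic*, Math. Z. 287 (2017).
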